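\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\sa{\mathsf{a}}
\def\sb{\mathsf{b}}

\begin{document}
\title{Uniquely ergodic smooth flows and diffeomorphisms with positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any compact invariant set of a smooth flow or diffeomorphism can be placed in a $C^\infty$ system on a closed manifold so that it carries all invariant probability measures. Consequently, every ergodic transformation of finite entropy is isomorphic to a uniquely ergodic $C^\infty$ diffeomorphism of $S^4\times S^1$. This answers Herman's question whether a smooth diffeomorphism of positive entropy can be uniquely ergodic. We also determine all entropy functions of $C^\infty$ diffeomorphisms, and we construct a uniquely ergodic flow of positive entropy in dimension four, the least possible.
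\end{abstract}
\maketitle

\section{Introduction}

A smooth dynamical system with positive entropy is usually expected to have many invariant measures. For surface diffeomorphisms this is a theorem of Katok~\cite{Kat80}: positive entropy forces horseshoes, and with them infinitely many periodic orbits. Three-dimensional flows without fixed points behave in the same way~\cite{LimSar19}. In higher dimensions, zero Lyapunov exponents obstruct the closing arguments behind these results, and it has been unclear how much of the conclusion survives.

The problem also arises in the search for indicators of chaos that do not depend on a choice of time. Gelfert and Motter~\cite{GelMot10} described the effect of a time reparameterization on entropy, pressure, exponents, and dimensions. A regular reparameterization merely reweights each invariant measure. The collection of ergodic measures, and the subcollection with positive entropy, therefore belong to the orbit structure. A singular reparameterization can destroy measures~\cite{Ohn80,SunYouZho09}, but it requires fixed points, which carry measures of their own. This leaves open which collections of measures a smooth system can have at all.

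The extreme case is a question of Herman~\cite{Her98}: can a smooth diffeomorphism of a closed manifold have positive topological entropy and only one invariant probability measure? Herman had found a minimal analytic diffeomorphism with positive entropy~\cite{Her81}, but it is not uniquely ergodic. Katok conjectured that the entropies of ergodic measures always fill the interval $[0,h_{\rm top})$, which would give a negative answer. See~\cite{Sun10,QuaSoo16} for results in that direction under additional hypotheses. Without smoothness the answer is positive. Every ergodic transformation has a uniquely ergodic topological model~\cite{Jew70,Kri72}, and B\'eguin, Crovisier, and Le~Roux~\cite{BegCroLeR07} built minimal uniquely ergodic homeomorphisms of tori with positive entropy. Smooth models of arbitrary finite entropy systems are also known~\cite{LinTho78}, but they come with a multitude of other invariant measures.

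In this paper we remove all the unwanted measures within the $C^\infty$ category. We prove that: ($i$)~any compact invariant set of a smooth flow or diffeomorphism carries all invariant measures of some smooth system on a closed manifold; ($ii$)~every ergodic transformation of finite entropy has a uniquely ergodic $C^\infty$ model on $S^4\times S^1$; ($iii$)~the entropy functions of $C^\infty$ diffeomorphisms are exactly the nonnegative, affine, upper semicontinuous functions on metrizable Choquet simplices; ($iv$)~uniquely ergodic smooth flows of positive entropy exist precisely in dimensions four and higher. To our knowledge, no uniquely ergodic smooth system of positive entropy on a closed manifold was known. Our examples are not minimal, and their invariant measures are singular.

The main construction lets a circle coordinate increase everywhere off a small closed set, and prevents any orbit from going around the circle indefinitely. To stop the orbits we use two open traps, one for each direction of time, whose statistics are concentrated on the prescribed set. Several ingredients have antecedents. Trapping and mirror symmetry are the principles behind Wilson's plugs~\cite{Wil66}. Cancelling growth by exchanging expanding and contracting directions is an idea of Ma\~n\'e and Bochi~\cite{Boc02}. Wandering domains that follow prescribed itineraries near a horseshoe go back to Colli and Vargas~\cite{ColVar01}.

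Section~\ref{sec:2} fixes notation and records two facts about changes of time. Section~\ref{sec:3} constructs the traps. The realization theorems and their consequences for entropy are proved in Section~\ref{sec:4}. Section~\ref{sec:5}, which uses a different construction, treats dimension four. We close with some open problems.

\section{Invariant measures and time reparameterizations}\label{sec:2}

Smooth always means $C^\infty$. A \emph{subshift} is a nonempty closed shift-invariant set of two-sided sequences over a finite alphabet. We say that a flow or a diffeomorphism is \emph{carried by} a compact invariant set $Y$ if every invariant Borel probability measure is supported on $Y$. A \emph{copy} of a given compact system is an invariant set on which the dynamics is topologically conjugate to it, with the same time parameter.

We use two standard facts. First, every closed subset of a manifold is the zero set of a nonnegative smooth function. Second, if $W$ is a smooth vector field on an open set $U$, then there is a smooth function $\eta>0$ on $U$ such that $\eta W$, extended by zero, is smooth. Both follow by summing bump functions with sufficiently small coefficients.

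Let $\Phi$ be the flow of a vector field $X$ on a closed manifold $M$. Given a smooth function $r>0$, let $\Phi_r$ be the flow of $X/r$. Then $\mu\mapsto\mu_r=r\mu/\int r\,d\mu$ is a bijection between the invariant probability measures of the two flows. For ergodic $\mu$, Abramov's formula reads
\begin{equation}\label{abr}
h_{\mu_r}(\Phi_r)\int r\,d\mu=h_\mu(\Phi)
\end{equation}
(see~\cite{GelMot10}). Thus being uniquely ergodic with positive entropy does not depend on the parameterization.

\begin{example}[Elimination of measures by a singular time change]\label{ex:sing}
Let $v$ be a vector field on a closed manifold $N$ with a compact invariant set $Y$, and let $\psi\ge0$ be smooth with zero set $Y$. On $N\times\bR/\bZ$ consider
\[
\cos^2(\pi s)\,\big(v+(\psi+\sin^2\pi s)\,\partial_s\big).
\]
The coordinate $s$ never decreases and cannot cross $1/2$. Every invariant measure therefore lives on $Y\times\{0\}$ and on the set of fixed points $N\times\{1/2\}$. If $Y$ is uniquely ergodic with positive entropy, the time-one map already violates the intermediate entropy conjecture. We claim no priority for this elementary observation. The difficulty in Herman's question is to dispense with the fixed points, and with any other invariant set that could take their place.
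\end{example}

To pass from flows to diffeomorphisms we will use a variable time step.

\begin{lemma}\label{lem:step}
Suppose that $\Phi=\{\Phi^t\}$ is carried by $Y$. Let $\tau>0$ be a smooth function on $M$, and put $F(p)=\Phi^{\tau(p)}(p)$. Then every $F$-invariant probability measure is supported on $Y$.
\end{lemma}

\begin{proof}
Given such a measure $\nu$, define $\bar\nu$ by
\[
\int g\,d\bar\nu=\int\!\!\int_0^{\tau(p)}g(\Phi^t(p))\,dt\,d\nu(p).
\]
For smooth $g$ we have $\int Xg\,d\bar\nu=\int(g\circ F-g)\,d\nu=0$. Hence $\bar\nu$ is a finite $\Phi$-invariant measure, and it is supported on $Y$. So the flow orbit of $\nu$-almost every $p$ meets $Y$, which means that $p\in Y$.
\end{proof}

\section{Closed orbits and traps}\label{sec:3}

Throughout this section, $v$ is a compactly supported smooth vector field on $\bR^d$ with flow $\varphi^t$, and $Y$ is a compact invariant set. We assume that some point $a\in Y$ satisfies
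\begin{equation}\label{vol}
\sup_{t\ge0}\,\big|\log\det D_a\varphi^t\big|<\infty .
\end{equation}
Our aim is to make an open set of orbits follow $Y$ for longer and longer times, although $\varphi^t$ may expand along $Y$.

\begin{lemma}\label{lem:rot}
If $L$ is a real $d\times d$ matrix with $\det L>0$, then there is $O\in SO(d)$ such that all eigenvalues of $OL$ have modulus $(\det L)^{1/d}$.
\end{lemma}

\begin{proof}
Write $L=K_1DK_2$ with $K_1,K_2\in SO(d)$ and $D$ positive diagonal. Let $\Pi\in SO(d)$ permute the basis vectors cyclically, up to sign, and put $O=K_2^{-1}\Pi K_1^{-1}$. Then $OL$ is conjugate to $\Pi D$, and $(\Pi D)^d=\pm(\det L)\,{\rm Id}$.
\end{proof}

We add a coordinate $z\in\bR/4\bZ$ and fix smooth functions $\rho,\sigma,\beta\ge0$ of $z$ such that:
\begin{itemize}
\item $\rho$ is even, is supported in $(-1,1)$, and $\rho(0)=1$;
\item $\sigma$ is even, vanishes only at $0$, and $\sigma-1$ is supported in $(-1,1)$;
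\item $\beta$ is supported in $(2,3)$ and has integral $1$.
\end{itemize}
Let $\varepsilon>0$. A solution of $\dot x=\rho(z)v(x)$, $\dot z=\sigma(z)+\varepsilon\rho(z)$ that starts at $(x,-1)$ arrives at $(\varphi^{T(\varepsilon)}(x),1)$, where
\[
T(\varepsilon)=\int_{-1}^1\frac{\rho\,dz}{\sigma+\varepsilon\rho}.
\]
Since $\sigma(z)=O(z^2)$, we have $T(\varepsilon)\to\infty$ as $\varepsilon\to0$.

\begin{proposition}\label{prop:closed}
There is a family of vector fields on $\bR^d\times\bR/4\bZ$,
\begin{equation}\label{family}
X_\lambda:\qquad \dot x=\rho(z)v(x)+w_\xi(x,z),\qquad \dot z=\sigma(z)+\varepsilon\rho(z),
\end{equation}
depending smoothly on a parameter $\lambda=(\varepsilon,\xi)$ in a Euclidean space, with the following properties.
\begin{enumerate}
\item The field $w_\xi$ is affine in $x$ and vanishes unless $z\in(1,2)$.
\item For $\varepsilon>0$, let $G_\lambda$ be the return map to $\{z=-1\}$. There are parameters $\lambda_n^\pm=(\varepsilon_n,\xi^\pm_n)$, $n\ge1$, with $\varepsilon_n>0$ and $|\lambda_n^\pm|\le2^{-n^3}$, such that $a$ is a hyperbolic attracting fixed point of $G_{\lambda_n^+}$ and a hyperbolic repelling fixed point of $G_{\lambda_n^-}$.
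\end{enumerate}
\end{proposition}

\begin{proof}
Take positive $\varepsilon_n\to0$ and put
\[
b_n=\varphi^{T(\varepsilon_n)}(a),\qquad L_n=D_a\varphi^{T(\varepsilon_n)},\qquad \Delta_n=(\det L_n)^{1/d}.
\]
Let $O_n$ be given by Lemma~\ref{lem:rot} for $L_n$. By compactness and~\eqref{vol}, we may assume that $b_n$ and $O_n$ converge and that $\Delta_n$ has a positive limit. The two sequences of affine maps
\[
B_n^\pm(x)=a+e^{\mp1/n}\Delta_n^{-1}O_n(x-b_n)
\]
then converge to the same orientation preserving affine automorphism $B$. The map $B_n^\pm\circ\varphi^{T(\varepsilon_n)}$ fixes $a$, and its eigenvalues there have modulus $e^{\mp1/n}$.

The group of orientation preserving affine automorphisms is connected. Choose in it a smooth path $A_z$, $z\in[1,2]$, from the identity to $B$, and a smooth function $\gamma(z)$ going from $0$ to $1$, both constant near the endpoints. For $\xi$ in the Lie algebra of this group, let $w_\xi(\cdot,z)$ be the vector field that generates the isotopy $z\mapsto\exp(\gamma(z)\xi)\circ A_z$. As $\dot z=1$ on $[1,3]$, we get
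\[
G_\lambda=\exp(\xi)\circ B\circ\varphi^{T(\varepsilon)} .
\]
For large $n$ we can write $B_n^\pm=\exp(\xi_n^\pm)\circ B$ with $\xi_n^\pm\to0$. The bound on $|\lambda_n^\pm|$ is obtained by passing to a subsequence.
\end{proof}

We want an orbit to spend many turns near the $n$th attracting closed orbit and then switch to the next one. It must do so without using any intermediate value of $\lambda$, where we have no control. A further coordinate $s$ will serve as a counter.

\begin{lemma}\label{lem:count}
Let $\lambda_n$ be vectors with $|\lambda_n|\le2^{-n^3}$, and let $k_n$ be positive integers. There are smooth functions $\omega(s)$ and $\lambda(s)$ on $[-1,0]$, a nondegenerate compact interval $I\subset[-1/4,0)$, and integers $0=m_1<m_2<\cdots$ such that:
\begin{enumerate}
\item $\omega$ and $\lambda$ vanish to infinite order at $0$, and $0<\omega\le1/64$ on $[-1,0)$;
\item $m_{n+1}-m_n\ge k_n$;
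\item if $H$ is the time-one map of $\omega\,\partial_s$, then $\lambda=\lambda_n$ on $H^m(I)$ whenever $m_n\le m<m_{n+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\ge1$ let $\delta_n=2^{-(n+1)^2-2}$, and consider the intervals
\[
E_n=4^{-n}[-1,-\tfrac34],\qquad E_n'=4^{-n}[-\tfrac12,-\tfrac38].
\]
Note that $E_n'$ lies between $E_n$ and $E_{n+1}$. Choose $0<\delta_n'\le\delta_n$ with $|E_n'|/\delta_n'\ge k_n$. Put $\omega=\delta_n$ on $E_n$, $\omega=\delta_n'$ on $E_n'$, and $\omega=\delta_1$ to the left of $E_1$. Fill the gaps with rescaled versions of one monotone smooth step function. On $[-4^{-n},-4^{-n-1}]$ the $j$th derivative of $\omega$ is $O(4^{nj}\delta_n)$. Hence $\omega$ is smooth and vanishes to infinite order at $0$.

In the coordinate $u(s)=\int_{-3/16}^s\omega^{-1}$, the map $H$ is translation by $1$. Let $I=\{0\le u\le1/3\}$. The $u$-length of $E_n$ is at least $4$. So for $n\ge2$ there is an integer $m_n$ such that
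\[
J_n=\{m_n-\tfrac12\le u\le m_n-\tfrac14\}\subset E_n .
\]
Property (2) holds because $E_n'$ has $u$-length at least $k_n$.

Let $\lambda$ step from $\lambda_{n-1}$ to $\lambda_n$ on $J_n$ and be locally constant elsewhere on $[-1,0)$. This gives (3). The interval $J_n$ has length $\delta_n/4$, so the $j$th derivative of $\lambda$ on it is $O(\delta_n^{-j}2^{-(n-1)^3})$. This tends to zero for each $j$, which completes (1).
\end{proof}

\begin{proposition}\label{prop:trap}
There are a smooth vector field $X^0$ on $\bR^d\times\bR/4\bZ\times[-1,1]$ with $\dot s\ge0$, and a compact set $Z\subset\{|s|<1/2\}$, with the following properties.
\begin{enumerate}
\item[(a)] $Z$ contains $Y_0=Y\times\{0\}\times\{0\}$, and $X^0=v$ on $Y_0$.
\item[(b)] There are nonempty open sets $U^+$ and $U^-$ such that the forward orbit of $U^+$ lies in $Z\cap\{s<0\}$ and the backward orbit of $U^-$ lies in $Z\cap\{s>0\}$.
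\item[(c)] If a full orbit lies in $Z$ and $s$ is constant along it, then $s=0$. If this orbit is also recurrent, then it lies in $Y_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $g_n^+=G_{\lambda_n^+}$ and $g_n^-=G_{\lambda_n^-}^{-1}$. Both maps have $a$ as a hyperbolic attracting fixed point. Choose compact neighborhoods $Q_n^\pm$ of $a$ that are mapped into themselves by $g_n^\pm$ and whose iterates shrink to $a$. We take them so small that
\begin{equation}\label{near}
{\rm dist}(\varphi^t(x),Y)\le1/n\qquad\text{for } x\in Q_n^\pm,\quad 0\le t\le T(\varepsilon_n).
\end{equation}
Then choose $k_n$ such that $(g_n^\pm)^k(Q_n^\pm)\subset Q_{n+1}^\pm$ for all $k\ge k_n$.

Apply Lemma~\ref{lem:count} to $(\lambda_n^+,k_n)$ to define $\omega$ and $\lambda$ on $[-1,0]$, together with an interval $I^+$. Apply it to $(\lambda_n^-,k_n)$ and reflect $s\mapsto-s$ to define them on $[0,1]$, together with an interval $I^-\subset(0,1/4]$. The resulting functions are smooth on $[-1,1]$. We may use the same $m_n$ in both cases, since in the proof of the lemma these integers depend only on the $k_n$. With $H$ the time-one map of $\omega\,\partial_s$, we have
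\begin{equation}\label{plateau}
\lambda=\lambda_n^\pm\ \text{ on } H^{\pm m}(I^\pm)\qquad\text{for } m_n\le m<m_{n+1}.
\end{equation}

Define
\[
X^0=X_{\lambda(s)}+\beta(z)\,\omega(s)\,\partial_s .
\]
The coordinate $s$ changes only while $z\in(2,3)$, where $X_\lambda=\partial_z$ for every $\lambda$. Thus the return map to $\{z=-1\}$ is
\[
(x,s)\mapsto\big(G_{\lambda(s)}(x),H(s)\big)\qquad(0<|s|\le1/2).
\]
Consider the compact subsets
\[
K^+=Q_1^+\times\{-1\}\times I^+,\qquad K^-=Q_1^-\times\{-1\}\times H(I^-)
\]
of this section. Follow a point of $K^+$ forward, or a point of $K^-$ backward, and number its turns around the $z$-circle by $m=0,1,\dots$ By~\eqref{plateau}, the turns with $m_n\le m<m_{n+1}$ act on $x$ by $g_n^\pm$. By the choice of $k_n$ and induction, each of these turns begins and ends with $x\in Q_n^\pm$. Hence, by~\eqref{near},
\begin{equation}\label{pass}
{\rm dist}(x,Y)\le1/n\quad\text{during these turns, whenever } z\in[-1,1].
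\end{equation}
For the other values of $z$, the coordinate $x$ is moved by a bounded family of affine maps. So these half-orbits stay in a compact subset of $\{|s|<1/2\}$.

Let $Z$ be the closure of the union of $Y_0$, the forward orbit of $K^+$, and the backward orbit of $K^-$. Property (a) follows from $\lambda(0)=0$. For (b), flow the interior of $K^\pm$ in the section for an open interval of positive, respectively negative, times. The result is open because $X^0$ is transverse to the section.

It remains to prove (c). Any given number of turns takes a bounded time, uniformly on $K^\pm$, and $H^{\pm m}(I^\pm)$ tends to $0$. Therefore a point of $Z$ with $s\ne0$ lies on one of the half-orbits themselves, and $s$ is not constant along its orbit. Likewise, a point of $Z\setminus Y_0$ with $s=0$ is a limit of points whose turn numbers tend to infinity. By~\eqref{pass},
\[
Z\cap\{s=0,\ z=0\}=Y_0 .
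\]
On $\{s=0\}$ we have $\dot z=\sigma(z)$, and the only recurrent point of this circle flow is $z=0$. This proves (c).
\end{proof}

\section{Realization of invariant measures}\label{sec:4}

\subsection{Flows}

Nothing has been said about the orbits of $X^0$ outside $Z$. We now send them all into the traps.

\begin{theorem}\label{thm:flow}
Let $v$ be a compactly supported smooth vector field on $\bR^d$, and let $Y$ be a compact invariant set containing a point that satisfies~\eqref{vol}. Then there is a smooth flow on $S^{d+1}\times S^1$ that is carried by a copy of $Y$.

For any nonempty compact invariant set of any smooth flow on a closed manifold, the same conclusion holds for some $d$.
\end{theorem}

\begin{proof}
Identify $\bR^d\times\bR/4\bZ$ with an open subset of the sphere $P=S^{d+1}$. Let $M=P\times\bR/4\bZ$, with $s$ as the last coordinate, and take $X^0$, $Z$, and $U^\pm$ from Proposition~\ref{prop:trap}. Choose smooth functions $\kappa,\chi\ge0$ on $M$ as follows. The function $\kappa$ has compact support in $\bR^d\times\bR/4\bZ\times(-1,1)$ and equals $1$ on $Z$. The function $\chi$ has zero set $Z$ and equals $1$ for $s\in[1,3]$. Put
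\[
X=\kappa X^0+\chi\,\partial_s+W,
\]
where $W$ is tangent to the spheres $P\times\{s\}$, is supported in $1<s<3$, and will be chosen below. Whatever $W$ is, we have
\begin{equation}\label{mono}
\dot s\ge0\ \text{ on } M,\qquad \{\dot s=0\}\subset Z,\qquad X=X^0\ \text{ on } Z .
\end{equation}
In particular, properties (a)--(c) hold for $X$.

We first study $X$ on $P\times[-1,1]$, where $W=0$. The backward orbit of any point of $U^+$ reaches $P\times\{-1\}$. Indeed, otherwise $s$ would converge along it to some $s_*<0$. Its $\alpha$-limit set would then consist of full orbits with $s\equiv s_*$. These lie in $Z$ by~\eqref{mono}, contrary to (c).

The field $X$ is transverse to $P\times\{-1\}$. So there is a nonempty open set $V^+\subset P$ such that the forward orbit of every point of $V^+\times\{-1\}$ enters $U^+$ and stays in $\{-1\le s<0\}$ for all positive times. In the same way, there is a nonempty open set $V^-\subset P$ such that the backward orbit of every point of $V^-\times\{1\}$ stays in $\{0<s\le1\}$.

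Since $P$ is a sphere, there is a diffeomorphism $\Theta$ of $P$, isotopic to the identity, with
\begin{equation}\label{ns}
\Theta(P\setminus V^-)\subset V^+ .
\end{equation}
For instance, take a strong north--south map whose source lies in $V^-$, and follow it by a rotation that moves its sink into $V^+$. Choose $W$ so that the passage from $s=1$ to $s=3\equiv-1$ is given by $\Theta$.

We claim that no orbit crosses $P\times\{1\}$ more than twice. Suppose that an orbit crosses it at $(p,1)$ and has crossed it before. Then $p\notin V^-$. By~\eqref{ns}, the orbit next arrives in $V^+\times\{-1\}$, and it never crosses $P\times\{1\}$ again. This proves the claim.

Since $\dot s\ge0$, the claim shows that $\int_{-\infty}^\infty\dot s\,dt$ is finite along every orbit. By the ergodic theorem, $\int\dot s\,d\mu=0$ for every invariant probability measure $\mu$. Hence $\dot s$ vanishes on the support of $\mu$. By~\eqref{mono}, this support consists of full orbits in $Z$ with constant $s$. Almost every point is recurrent, so (c) gives $\mu(Y_0)=1$. By (a), the set $Y_0$ is a copy of $Y$.

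For the last statement, embed the given manifold in some $\bR^{d-1}$ and extend its vector field to a compactly supported field $v_1$. On $\bR^{d-1}\times\bR$ let
\[
v(x,y)=\big(v_1(x),\,-y\,{\rm div}\,v_1(x)\big),
\]
cut off for large $|y|$. The divergence of $v$ vanishes on $\{y=0\}$, so~\eqref{vol} holds on $Y\times\{0\}$.
\end{proof}

\subsection{Diffeomorphisms}

The time-one map of a suspension flow has a whole circle of copies of each invariant measure of the base. A variable time step retains just one of them.

\begin{theorem}\label{thm:map}
Let $\Sigma$ be a nonempty compact invariant set of a smooth diffeomorphism $f$ of a closed manifold. For some $n$ there is a smooth diffeomorphism of $S^n\times S^1$, isotopic to the identity, that is carried by a copy of $(\Sigma,f)$.

For every subshift the same conclusion holds with $n=4$.
\end{theorem}

\begin{proof}
Consider the suspension flow of $f$ with roof $1$, and let $\theta\in\bR/\bZ$ be its height coordinate. Let $Y$ be the suspension of $\Sigma$. Theorem~\ref{thm:flow} gives a flow $\Phi$ on $M=S^n\times S^1$ that is carried by a copy $Y_0$ of $Y$. The identification of $Y$ with $Y_0$ is the restriction of a smooth embedding. Hence there is a smooth function $u$ on $M$ that equals $\sin^2\pi\theta$ on $Y_0$.

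For small $\epsilon>0$ the map
\[
F(p)=\Phi^{1+\epsilon u(p)}(p)
\]
is $C^1$-close to $\Phi^1$, so it is a diffeomorphism isotopic to the identity. By Lemma~\ref{lem:step}, every $F$-invariant probability measure lives on $Y_0$. There we have
\[
\theta\circ F=\theta+\epsilon\sin^2\pi\theta\pmod 1,
\]
and the only invariant probability measure of this circle map is the point mass at $0$. Thus $F$ is carried by $Y_0\cap\{\theta=0\}$. On this set $F=\Phi^1$ is conjugate to $f|_\Sigma$.

For a subshift, it suffices to realize its suspension in $\bR^3$ with property~\eqref{vol}. Take Smale's horseshoe map with derivative $\pm{\rm diag}(3,1/3)$ on the horseshoe. It extends to a diffeomorphism $g$ of $\bR^2$ that is isotopic to the identity with compact support. For large $k$, the subshift is conjugate to the restriction of $f=g^k$ to a compact invariant subset $\Sigma$ of the horseshoe.

By means of the isotopy, the suspension flow of $f$ becomes a smooth flow with $\dot\theta=1$ on $\bR^2\times\bR/\bZ$, which we regard as an open subset of $\bR^3$. Cut off its vector field away from the compact set $Y$ that suspends $\Sigma$. Since $\det Df=1$ on $\Sigma$, condition~\eqref{vol} holds. The argument above now applies with $d=3$.
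\end{proof}

\subsection{Unique ergodicity and entropy}

Krieger's version~\cite{Kri72} of the Jewett--Krieger theorem states that every ergodic automorphism of a Lebesgue probability space with finite entropy is isomorphic to a uniquely ergodic subshift. Together with Theorem~\ref{thm:map}, this gives a smooth Jewett--Krieger theorem.

\begin{corollary}\label{cor:JK}
Every ergodic automorphism of a Lebesgue probability space with finite entropy is isomorphic to a uniquely ergodic $C^\infty$ diffeomorphism of $S^4\times S^1$, endowed with its invariant measure.
\end{corollary}

The entropy hypothesis is necessary, because diffeomorphisms of closed manifolds have finite topological entropy.

\begin{example}[A uniquely ergodic Bernoulli diffeomorphism]
For each $h>0$, Corollary~\ref{cor:JK} gives a smooth diffeomorphism whose only invariant measure is Bernoulli with entropy $h$. Its topological entropy is $h$, and by Ruelle's inequality it has both positive and negative Lyapunov exponents. Yet it has no periodic point and no measure of zero entropy, and the Birkhoff averages of each continuous function converge uniformly to a constant.
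\end{example}

\begin{corollary}\label{cor:ent}
Let $K$ be a nonempty compact metrizable Choquet simplex and let $h\colon K\to[0,\infty)$. The following are equivalent.
\begin{enumerate}
\item There are a $C^\infty$ diffeomorphism of a closed manifold and an affine homeomorphism from $K$ onto its set of invariant probability measures that identifies $h$ with the entropy function.
\item The function $h$ is affine and upper semicontinuous.
\end{enumerate}
In {\rm(1)} the manifold can always be taken to be $S^4\times S^1$.
\end{corollary}

\begin{proof}
Entropy is affine, and for $C^\infty$ maps it is upper semicontinuous by Newhouse's theorem~\cite{New89}. Conversely, Downarowicz and Serafin~\cite{DowSer03} proved that every pair $(K,h)$ as in (2) is realized by a subshift. Apply Theorem~\ref{thm:map} to this subshift.
\end{proof}

In particular, every nonempty compact set $E\subset[0,\infty)$ is the set of entropies of the ergodic measures of a smooth diffeomorphism. To see this, let $K$ be the simplex of probability measures on $E$ and let $h$ be the mean.

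\begin{corollary}\label{cor:time}
Every aperiodic ergodic flow of finite entropy on a Lebesgue probability space is isomorphic, after a measurable time change, to a uniquely ergodic $C^\infty$ flow on $S^4\times S^1$.
\end{corollary}

\begin{proof}
By Ambrose's theorem~\cite{Amb41}, the flow is a special flow over an ergodic automorphism. This automorphism has finite entropy by Abramov's formula, so we may take it to be a uniquely ergodic subshift. A time change makes the roof equal to $1$. The flow $\Phi$ in the proof of Theorem~\ref{thm:map} is carried by a copy of this suspension.
\end{proof}

\section{Dimension of the phase space}\label{sec:5}

The preceding examples have dimension five. If the prescribed set is symmetric under time reversal, one dimension can be saved.

\subsection{A reversible uniquely ergodic set}

Let $S$ be a closed orientable hyperbolic surface and $N$ its unit tangent bundle. Let $v$ generate the geodesic flow on $N$, and let $R$ send each unit vector to its opposite. Then $R$ is an involution without fixed points, and $R_*v=-v$.

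\begin{lemma}\label{lem:sym}
The geodesic flow has a compact invariant set $Y=R(Y)$ on which it is uniquely ergodic and has positive entropy.
\end{lemma}

\begin{proof}
Take a pair of pants in $S$ with geodesic boundary, and cut it into a disk along two disjoint geodesic arcs. By the classical coding with cutting sequences (see~\cite{Ser86}), the geodesics that stay in the pair of pants correspond to the bi-infinite reduced words in $\sa^{\pm1},\sb^{\pm1}$. The flow on them is a suspension of the shift with a continuous positive roof, and reversing a geodesic inverts its word. It therefore suffices to find a uniquely ergodic subshift of reduced words that has positive entropy and is closed under inversion. We adapt a construction of Grillenberger~\cite{Gri73}.

Let $\mathcal W_0$ be a set of at least eight reduced words of equal length that is closed under inversion, each word beginning with $\sa$ and ending with $\sa^{-1}$. Given $\mathcal W_k$, with $c_k$ words of length $\ell_k$, let $\mathcal W_{k+1}$ consist of all words
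\[
w_1e_1w_2e_2\cdots e_{c_k-1}w_{c_k},
\]
where $(w_1,\dots,w_{c_k})$ is an ordering of $\mathcal W_k$ and $e_i\in\{\sb,\sb^{-1}\}$. This set has the same properties as $\mathcal W_0$. Let $\Sigma$ consist of the sequences each of whose finite blocks occurs in a word of some $\mathcal W_k$. It is a subshift of reduced words, and it is closed under inversion. Every word of $\mathcal W_k$ occurs arbitrarily far from both ends of later words, and hence occurs in $\Sigma$.

We have $c_{k+1}\ge c_k!\ge(c_k/e)^{c_k}$ and $\ell_{k+1}+1=c_k(\ell_k+1)$. Therefore
\[
\frac{\log c_{k+1}}{\ell_{k+1}+1}\ge\frac{\log c_k}{\ell_k+1}-\frac1{\ell_k+1}.
\]
Since $\sum_k(\ell_k+1)^{-1}\le2(\ell_0+1)^{-1}$ and $\log8>2$, the entropy of $\Sigma$ is positive.

Finally, fix a word $u$. Apart from its two ends, a block of $\Sigma$ of length $m$ is a succession of words of $\mathcal W_{k+1}$ separated by single letters. Each of these is built from every word of $\mathcal W_k$, used exactly once. So the frequency of $u$ in the block differs by $O(|u|/\ell_k+\ell_{k+1}/m)$ from a number that depends only on $u$ and $k$. Letting $m\to\infty$ and then $k\to\infty$ shows that all invariant measures agree on the cylinder of $u$.
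\end{proof}

\subsection{Four-dimensional flows}

\begin{theorem}\label{thm:four}
The four-manifold $N\times S^1$ admits a uniquely ergodic $C^\infty$ flow with positive topological entropy. For all but countably many $t$, its time-$t$ map is a uniquely ergodic diffeomorphism with positive entropy. No closed manifold of smaller dimension admits such a flow.
\end{theorem}

\begin{proof}
Let $M$ be obtained from $N\times[-1,1]$ by identifying $(x,1)$ with $(Rx,-1)$. Rotating the fibers of $N$ gives an isotopy from the identity to $R$, so $M$ is diffeomorphic to $N\times S^1$. Take $Y$ from Lemma~\ref{lem:sym} and a smooth $R$-invariant function $\psi\ge0$ with zero set $Y$. With $\rho$ and $\sigma$ as in Section~\ref{sec:3}, let
\[
X=\rho(z)\,v+\big(\sigma(z)+\rho(z)\psi(x)\big)\,\partial_z .
\]
This field equals $\partial_z$ near $z=\pm1$, so it is smooth on $M$. It equals $v$ on $Y\times\{0\}$.

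The involution $(x,z)\mapsto(Rx,-z)$ of $N\times[-1,1]$ sends $X$ to $-X$. If $x\notin Y$, the orbit of $(x,0)$ reaches a point $(x',1)$ in finite time. By symmetry, the orbit of $(Rx',-1)$ reaches $(Rx,0)$. Since $(x',1)$ and $(Rx',-1)$ are identified, the return map of the transverse section $(N\setminus Y)\times\{0\}$ is exactly $R$. Let $U$ be the open set swept out by the orbits through this section. All these orbits are closed.

Because $N$ is connected and $Y\ne\emptyset$, the manifold $(N\setminus Y)/R$ has no compact component. Every such manifold admits a smooth real function without critical points~\cite{Hir61}. Lift this function to $N\setminus Y$ and extend it to be constant on orbits. We obtain a smooth function $\mathcal I$ on $U$, without critical points, such that $X\mathcal I=0$.

Fix a Riemannian metric on $M$, and choose $\eta>0$ on $U$ so that
\[
X'=X+\eta\,\nabla\mathcal I
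\]
extends smoothly to $M$ with $X'=X$ off $U$. The sets $M\setminus U$ and $U$ remain invariant. In $U$ the function $\mathcal I$ increases strictly along the orbits of $X'$, so $U$ contains no recurrent point. An orbit in $M\setminus U$ that does not lie in $Y\times\{0\}$ never meets $\{z=0\}$. Its coordinate $z$ then moves strictly monotonically in an arc of the circle, so it is not recurrent either. By the Poincar\'e recurrence theorem, the flow $\Phi$ of $X'$ is carried by $Y\times\{0\}$. This proves the first statement.

The invariant measure $\mu$ is ergodic for $\Phi^t$ for all but countably many $t$. Fix such a $t$, say $t>0$, and let $\nu$ be a $\Phi^t$-invariant probability measure. Then $t^{-1}\int_0^t\Phi^s_*\nu\,ds$ is invariant under the flow and hence equals $\mu$. By ergodicity, $\Phi^s_*\nu=\mu$ for almost every $s$. Thus $\nu=\mu$.

Finally, a uniquely ergodic flow with positive entropy has neither fixed points nor closed orbits. Flows in dimension at most two have zero entropy~\cite{You77}. A smooth three-dimensional flow with positive entropy and no fixed points has closed orbits~\cite{LimSar19}. This proves the last statement.
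\end{proof}

\begin{remark}
The product with the circle flow $\dot\theta=\sin^2\pi\theta$, or with its time-one map, has the same invariant measures as the original system, placed at $\theta=0$. Hence Theorem~\ref{thm:four} yields examples in every dimension at least four, and Corollaries~\ref{cor:JK}--\ref{cor:time} yield models in every dimension at least five.
\end{remark}

\section{Concluding remarks}

In dimension four and higher, positive entropy and nonzero Lyapunov exponents of a smooth flow imply neither the existence of periodic orbits nor any variety of statistical behavior. By~\eqref{abr}, this separation between the usual indicators of chaos persists under every regular change of time. In the uniquely ergodic examples all continuous potentials share one equilibrium state, so the synchronization that is achieved in~\cite{GelMot10} by a special choice of time holds for every choice.

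Several questions are not settled by our methods. The constructions leave a proper closed invariant set, and we do not know whether a smooth diffeomorphism of positive entropy can be both minimal and uniquely ergodic. In particular, we do not address the classical problem of realizing an ergodic system with a smooth invariant measure. Functions that vanish to infinite order are essential in both constructions, so the real analytic case is left open. Lastly, Katok's theorem and Theorem~\ref{thm:four} decide Herman's question for diffeomorphisms in every dimension except three.

\end{document}
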